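\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cTH}{\mathcal{TH}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zh}{\mathbb{Z}[1/2]}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\lr}[1]{\langle #1\rangle}

\title[Stable homology of level 2 and Torelli groups]{Stable homology of the level 2 mapping class group and the Torelli group of a nonorientable surface}
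\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $N$ be a closed nonorientable surface whose genus is large compared with $k$. We prove that the $k$-th integral homology group of the Torelli group of $N$ is finitely generated, and that rationally it is an algebraic representation of the special linear group. We identify the $k$-th homology of the group generated by crosscap slides, after inverting $2$, with that of a space independent of the genus. We also compute the $k$-th rational cohomology of every finite index subgroup of the mapping class group containing the Torelli group.
\end{abstract}

\maketitle

\section{Introduction}
The homology of the mapping class group $\M(N)$ of a closed nonorientable surface $N=N_g$ is independent of the genus $g$ in a range of degrees. This was proved by Wahl \cite{Wahl}, who deduced from \cite{GMTW} that the stable rational cohomology is a polynomial ring $\Q[\zeta_1,\zeta_2,\dots]$ with $\deg\zeta_i=4i$. Much less is known about the subgroups defined by the action on $H_1(N)$. Szepietowski \cite{Sz} showed that the level 2 subgroup coincides with the group $\Y(N)$ generated by crosscap slides, and asked for a finite generating set and for the abelianization. He found the former in \cite{Sz2}, and Hirose and Sato \cite{HS} computed the latter. For the Torelli group $\I(N)$, Hirose and Kobayashi \cite{HK} gave a normal generating set and left finite generation open.

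Here we study the homology of these groups in an arbitrary degree $k$, for $g$ large compared with $k$. There are three main results.
\begin{itemize}
\item Theorems \ref{fg} and \ref{alg} assert that $H_k(\I(N);\Z)$ is a finitely generated abelian group, and that $H_k(\I(N);\Q)$ is an algebraic representation of $\SL_{g-1}$.
\item Theorem \ref{level} asserts that $\M(N)$ acts trivially on $H_k(\Y(N);\Zh)$. It identifies this group with the homology of the homotopy fibre of a map $\Omega_0^\infty MTO(2)\to B\Sp(\infty,\Z_2)^+$. In particular the group does not depend on $g$.
\item Theorem \ref{rational} asserts that every finite index subgroup containing $\I(N)$, such as the level $d$ subgroup for any $d$, has rational cohomology $\Q[\zeta_1,\zeta_2,\dots]$ in degrees at most $k$.
\end{itemize}
We also compute the invariant part of the rational cohomology of $\I(N)$ (Corollary \ref{invariants}). We make no attempt to optimise the bound on $g$. We do not determine the $2$-torsion of $H_k(\Y(N))$, or the nontrivial constituents of $H_k(\I(N);\Q)$.

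The closest earlier results concern orientable surfaces. Putman \cite{Put2} computed the stable rational cohomology of the level subgroups. Gaifullin \cite{Gai} recently proved finite generation and algebraicity for the homology of the Torelli group. From \cite{Gai} we take the plan of showing that transvections act unipotently and then applying bounded generation. The idea of inverting the level goes back to Charney's work on congruence subgroups \cite{Ch1}.

Gaifullin obtains unipotence from the acyclicity of the complex of homologous curves. We use crosscap slides instead. We localise the homology of $\I(N)$ at a nontrivial character of an abelian group of transvections. Then we construct a highly acyclic complex of crosscaps, each of which has a slide detected by the character. The stabiliser of a simplex contains a group of braids of crosscaps, whose twisted homology vanishes in low degrees. The point is that the complex is defined by a bounded number of homological conditions.

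The paper is organised as follows. Section \ref{s2} collects known results. In Section \ref{s3} we prove that the relevant complexes are acyclic, and in Section \ref{s4} we deduce two vanishing theorems. They are applied to $\Y(N)$ in Section \ref{s5} and to $\I(N)$ in Section \ref{s6}.

\section{Preliminaries}\label{s2}
Throughout the paper $k$ is a homological degree, and \emph{large} means greater than a number depending only on $k$. We write $\Z_p=\Z/p\Z$. Homology is integral unless other coefficients are shown.

\subsection{Mapping class groups.}
Mapping classes fix the boundary pointwise. Put $n=g-1$ and $V=H_1(N;\Q)\cong\Q^n$. The Torelli group $\I(N)$ is the kernel of the action of $\M(N)$ on $H_1(N)$. Let $O_g$ be the isometry group of the intersection form $x\cdot y$ on $H_1(N;\Z_2)$. Let $w$ be the class such that $w\cdot x=x\cdot x$ for all $x$, and let $w_1\colon H_1(N)\to\Z_2$ be intersection with $w$. A curve is one-sided exactly when $w_1$ is nonzero on it.

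\begin{theorem}[Szepietowski \cite{Sz}, McCarthy--Pinkall \cite{MP}]\label{seq}
The actions on $H_1(N;\Z_2)$ and on $H_1(N)$ modulo torsion give exact sequences
\begin{gather*}
1\to\Y(N)\to\M(N)\to O_g\to 1,\\
1\to\I(N)\to\Y(N)\to\GL(n,\Z)[2]\to 1,
\end{gather*}
where $[2]$ denotes the level $2$ congruence subgroup.
\end{theorem}

The twist subgroup $\T(N)$ is the kernel of the determinant of the action on $V$. It is generated by Dehn twists, and crosscap slides have determinant $-1$ (see \cite{Sz}). The group $\M(N)$ is of type $FP_\infty$ \cite{Iv}. Let $\M_\infty$ be the union of the groups $\M(N_{g,1})$, where $N_{g,1}$ has one boundary component.

\begin{theorem}[Wahl \cite{Wahl}, with \cite{GMTW}]\label{wahl}
For large $g$ the maps $\M(N_g)\leftarrow\M(N_{g,1})\to\M_\infty$ induce isomorphisms on homology in degrees at most $k$. The homology of $\M_\infty$ is that of $\Omega^\infty_0MTO(2)$, and $H^*(\M_\infty;\Q)=\Q[\zeta_1,\zeta_2,\dots]$ with $\deg\zeta_i=4i$.
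\end{theorem}

\subsection{Arithmetic groups.}
An \emph{even transvection} is a conjugate in $\GL(n,\Z)$ of the square of the elementary matrix $e_{12}$. Algebraic representations are finite dimensional and defined over $\Q$.

\begin{theorem}\label{arith}
Let $n\ge3$ and let $\Lambda$ have finite index in $\SL(n,\Z)$.
\begin{enumerate}
\item The group $\Lambda$ is of type $FP_\infty$ \cite{BS}.
\item The group $\SL(n,\Z)$ is a product of finitely many cyclic subgroups generated by elementary matrices $e_{ij}$ \cite{CK}.
\item Even transvections generate $\SL(n,\Z)[2]$. Every finite dimensional representation of $\Lambda$ over $\Q$ agrees on a finite index subgroup with an algebraic representation of $\SL_n$ \cite{BMS}.
\item Let $n$ be large. In degrees at most $k$, $H^*(\Lambda;\Q)$ is an exterior algebra on classes of degrees $5,9,13,\dots$ restricted from $\SL(n,\Z)$. In these degrees
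\[H^*(\Lambda;W)=H^*(\Lambda;\Q)\otimes W^{\SL_n}\]
for every algebraic representation $W$.
\end{enumerate}
\end{theorem}
Part (4) is Borel's theorem \cite{Bo}. For a range independent of $W$ see Li and Sun \cite{LS}.

\subsection{Homological tools.}
We use the following standard facts; see \cite{Br} for the first two.
\begin{itemize}
\item[(H1)] If $P$ is subnormal in $G$ and $H_q(P;K)=0$ for $q\le k$, then $H_q(G;K)=0$ for $q\le k$.
\item[(H2)] Let $G$ act on a $k$-acyclic simplicial complex. The ordered chain complex gives a spectral sequence converging to $H_{p+q}(G;K)$ for $p+q\le k$. Its term $E^1_{p,q}$ is a sum of groups $H_q(G_\sigma;K)$. Here $\sigma$ is a nonempty simplex with at most $p+1$ vertices, and $G_\sigma$ is the subgroup fixing each vertex of $\sigma$.
\item[(H3)] Consider a map between the spectral sequences of two fibrations. Suppose that both second pages are given by the universal coefficient formula in terms of their two edges, and that the map is an isomorphism on the base edge and on the abutment. Then it is an isomorphism on the fibre edge \cite{Ze}. For the conclusion in degrees at most $k$, the hypotheses are needed only up to a degree depending on $k$.
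\end{itemize}
A complex is \emph{$k$-acyclic} if its reduced homology vanishes in degrees at most $k$. For $k=-1$ this means nonempty, and for $k=-2$ it is no condition. The join of a $k$-acyclic complex with any complex is $k$-acyclic.

The next lemma is a form of the nerve theorem (compare \cite{MvdK}). Let $X$ and $Z$ be simplicial complexes, and let some pairs $(\sigma,z)$ of their simplices be declared \emph{compatible}. Assume that compatibility passes to faces, and that the empty simplex is compatible with everything. Let $X_z\subseteq X$ and $Z_\sigma\subseteq Z$ consist of the simplices compatible with $z$ and with $\sigma$ respectively.

\begin{lemma}\label{nerve}
Suppose that $Z_\sigma$ is $(k+1)$-acyclic whenever $0\le|\sigma|\le k+2$, and that $X_z$ is $(k-1)$-acyclic whenever $1\le|z|\le k+2$. Then $\tH_k(X)$ is generated by the images of the groups $\tH_k(X_z)$, where $z$ ranges over the vertices of $Z$.
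\end{lemma}
\begin{proof}
Take the double complex spanned by compatible pairs with $\dim z=p\ge-1$ and $\dim\sigma=q\ge-1$. By the first hypothesis its total homology vanishes in degree $k-1$. It has a spectral sequence with $E^1_{p,q}=\bigoplus_z\tH_q(X_z)$, in which $E^1_{-1,k}=\tH_k(X)$. By the second hypothesis, only $d^1$ can hit this term. Hence $d^1$ is onto.
\end{proof}
We express the conclusion by saying that $X$ \emph{reduces} to the complexes $X_z$. If repeated reductions lead to subcomplexes each of which lies in the star of a vertex of $X$, then $\tH_k(X)=0$.

\subsection{Subsurfaces and handles.}
For a compact connected surface $F$, let $\widehat F$ be $F$ with its boundary capped by discs, and put $h(F)=\dim H_1(\widehat F;\Z_2)$. We write $F\setminus\sigma$ for the compact surface obtained by cutting along $\sigma$, and call its components \emph{pieces}. Cutting along $j$ disjoint arcs or curves gives at most $j+1$ pieces, whose values of $h$ add up to at least $h(F)-2j$. As usual, isotopy classes of objects disjoint from $\sigma$ and not parallel to it are identified with isotopy classes in $F\setminus\sigma$. A \emph{handle} is a subsurface homeomorphic to a torus with one hole.

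\begin{lemma}\label{handle}
Let $h(F)\ge12$, and let $f$ be a homomorphism from $H_1(F)$ to an abelian group generated by four elements. Then $f$ vanishes on some handle. Moreover, every value of $f$ is attained on a nonseparating simple closed curve.
\end{lemma}
\begin{proof}
The surface $F$ contains an orientable subsurface of genus $5$ with one boundary component. On such a surface of genus $j$, a homomorphism to a cyclic group is a multiple of the intersection number with a nonseparating curve. So it vanishes on a subsurface of genus $j-1$ with one boundary component. Four applications give the handle.

Let $a,b$ be curves in this handle meeting once, and let $u\in H_1(F)$. Cut along $a$ and collapse the two new boundary circles to points, so that $b$ becomes an arc. Push one of its endpoints along a loop representing $u$ modulo $\lr{a,b}$. The new arc is embedded. It closes up in $F$ to a simple curve which meets $a$ once and represents $u$ modulo $\lr{a,b}$.
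\end{proof}

\section{Complexes of curves on marked surfaces}\label{s3}
A \emph{marking} of $F$ is a homomorphism $m$ from $H_1(F)$ to an abelian group whose order is a product of at most four primes, not necessarily distinct. Subsurfaces and pieces inherit the marking. A handle is \emph{null} if $m$ vanishes on it. Markings and null handles were used for orientable surfaces by Putman \cite{Put1}. All bounds below are independent of $m$ and of the number of boundary components.

A system $\sigma$ of disjoint curves and arcs is \emph{harmless} if $F\setminus\sigma$ is connected and $m(H_1(F\setminus\sigma))=m(H_1(F))$. Disjoint arcs are allowed to share endpoints. Subsystems of harmless systems are harmless. If $\sigma$ is harmless, then $\sigma\cup\tau$ is harmless in $F$ exactly when $\tau$ is harmless in $F\setminus\sigma$.

Let $D\subset F$ be finite and nonempty, and let $\eta$ be a nonzero homomorphism from $H_1(F,D)$ to an abelian group. The vertices of the complex $\cA(F,D,\eta)$ are the isotopy classes of arcs which meet $D$ exactly in their endpoints and on which $\eta\ne0$. Arcs parallel to the boundary are allowed. Simplices are systems of disjoint arcs.

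\begin{lemma}\label{flow}
The complex $\cA(F,D,\eta)$ is contractible.
\end{lemma}
\begin{proof}
This is Hatcher's surgery argument \cite{Ha}. Arcs generate $H_1(F,D)$, so there is a vertex $a_0$. Put $a_0$ and the arcs of a given finite subcomplex in minimal position. Let $a$ be the arc whose crossing with $a_0$ is nearest to the initial point of $a_0$. Surgery along the initial segment of $a_0$ gives two arcs whose classes add up to that of $a$. One of them, $a'$, has $\eta(a')\neq0$.

The arc $a'$ is disjoint from $a$, and from every arc of the subcomplex disjoint from $a$. Replacing $a$ by $a'$ therefore changes the inclusion of the subcomplex by a homotopy. It also lowers the number of crossings with $a_0$. After finitely many steps we are in the star of $a_0$.
\end{proof}

The next four statements are proved by induction on $k$, beginning with $k=-2$. In each proof it remains to show that $\tH_k$ vanishes. In applications of Lemma \ref{nerve}, compatible means disjoint unless we say otherwise.

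Let $\cH(F)$ be the complex of systems of disjoint null handles.

\begin{lemma}\label{handles}
If $\partial F\ne\emptyset$ and $h(F)$ is large, then $\cH(F)$ is $k$-acyclic.
\end{lemma}
\begin{proof}
Suppose that $F$ is divided along circles into connected subsurfaces $E$ and $F'$, with $h(F')$ large. Initially $E$ is a collar of a boundary component. If $E\cap F'$ has at least two components, let $D$ consist of two points on different components, and let $\eta\colon H_1(F',D)\to H_0(D)$ be the boundary map. Otherwise let $D$ be one point of $E\cap F'$, and let $\eta$ be the map to $H_1(\widehat{F'};\Z_2)$. In both cases an arc with $\eta\ne0$ is nonseparating.

Apply Lemma \ref{nerve} to $X=\cH(F')$ and $Z=\cA(F',D,\eta)$. The complexes $Z_\sigma$ are contractible by Lemma \ref{flow}. The complex $X_z$ is the join of the complexes $\cH(P)$ over the pieces $P$ of $F'\setminus z$. Some $h(P)$ is large, so $X_z$ is $(k-1)$-acyclic. Thus $\cH(F')$ reduces to the complexes $\cH(F'\setminus a)$, for vertices $a$ of $Z$.

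Add a band along $a$ to $E$ and repeat. In the first case above $h(E)$ increases. In the second, either $h(E)$ increases or $E\cap F'$ becomes disconnected. So $h(E)\ge12$ after at most $24$ steps. Then $E$ contains a null handle, whose star contains $\cH(F')$.
\end{proof}

Let $D\subset\partial F$ be finite and nonempty. A \emph{tethered handle} is a null handle together with an arc in its complement joining its boundary to $D$. Let $\cTH(F,D)$ be the complex of systems of tethered handles which are disjoint away from $D$. The complement of such a system is connected and carries the whole image of $m$.

\begin{lemma}\label{tethered}
If $h(F)$ is large, then $\cTH(F,D)$ is $k$-acyclic.
\end{lemma}
\begin{proof}
Apply Lemma \ref{nerve} with $Z=\cH(F)$. Its hypotheses hold by Lemma \ref{handles} and by induction. So $\cTH(F,D)$ reduces to the complexes $X=\cTH(F\setminus H,D)$, for null handles $H$.

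Choose $*\in\partial H$. Apply the lemma again with $Z=\cA(F\setminus H,D\cup\{*\},\eta)$, where $\eta$ is the coefficient of $*$ in the boundary. The vertices of $Z$ are the arcs from $D$ to $*$. Each $Z_\sigma$ is contractible by Lemma \ref{flow}. Every piece cut out by $z$ contains a copy of a point of $D$. Hence $X_z$ is a join of complexes of tethered handles, one of which is $(k-1)$-acyclic. Finally, for a vertex $a$ of $Z$, the complex $X_a$ lies in the star of the tethered handle $H\cup a$.
\end{proof}

Now suppose that $D\subset\partial F$, and that $\eta\neq0$ vanishes on $\ker m\subseteq H_1(F)$. Let $\cB(F,D,\eta)\subseteq\cA(F,D,\eta)$ consist of the harmless systems.

\begin{lemma}\label{harmless}
If $h(F)$ is large, then $\cB=\cB(F,D,\eta)$ is $k$-acyclic.
\end{lemma}
\begin{proof}
First suppose that $\eta(e)\ne0$ for some boundary segment $e$ between consecutive points of $D$, which may coincide. Choose $*$ in the interior of $e$, and apply Lemma \ref{nerve} with $X=\cB$ and $Z=\cTH(F,\{*\})$. We have
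\[Z_\sigma=\cTH(F\setminus\sigma,\{*\}),\qquad X_z=\cB(F\setminus z,D,\eta),\]
and $\eta$ is still nonzero on $F\setminus z$. So the hypotheses hold by Lemma \ref{tethered} and by induction. For a vertex $z$, a neighbourhood of $e\cup z$ is a null handle. Choose a nonseparating arc $a$ in it joining the endpoints of $e$. Then $\eta(a)=\eta(e)$, and $X_z$ lies in the star of $a$ in $\cB$. This proves the special case.

In general, for a simplex $z$ of $\cA=\cA(F,D,\eta)$ with $1\le|z|\le k+2$, let $\cB(z)$ be the join of the complexes $\cB(P,D_P,\eta)$ over the pieces $P$ of $F\setminus z$. Here $D_P$ consists of the copies of points of $D$. Every piece has an arc of $z$ as a boundary segment. By the special case, $\cB(z)$ is $k$-acyclic.

Suppose that a surface is glued from pieces along arcs, and that $\tau$ is harmless in each piece. A path in a piece with endpoints off $\tau$ can be replaced by one avoiding $\tau$, so that the two paths form a loop in $\ker m$. Hence $\tau$ is harmless in the glued surface. It follows that $\cB(z)\subseteq\cB$, and that $\cB(z')\subseteq\cB(z)$ when $z\subseteq z'$.

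By the acyclic carrier theorem, there is a chain map $\psi$ from the barycentric subdivision of the $(k+1)$-skeleton of $\cA$ to $\cB$ which carries $z_0\subset\dots\subset z_p$ into $\cB(z_0)$. If $z_0\in\cB$, then $\cB(z_0)$ is the link of $z_0$ in $\cB$. So on the subdivided skeleton of $\cB$, both $\psi$ and the inverse of subdivision are carried by the star of $z_0$. They are therefore chain homotopic. Thus the identity of $\tH_k(\cB)$ factors through $\tH_k(\cA)=0$.
\end{proof}

Fix a marking $m$ of $N$. A connected subsurface $E$ is \emph{full} if $m(H_1(E))=m(H_1(N))$. A set $\cS=-\cS\subseteq H_1(N)$ is \emph{ample} if every full subsurface $E$ with $h(E)\ge12$ contains a simple closed curve which does not separate $E$ and whose class is in $\cS$. For a full subsurface $F$, let $\cC(F)$ be the complex of harmless systems of curves in $F$ with classes in $\cS$. The link of a simplex $\sigma$ is $\cC(F\setminus\sigma)$.

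\begin{theorem}\label{curves}
If $\cS$ is ample, $F$ is full and $h(F)$ is large, then $\cC(F)$ is $k$-acyclic.
\end{theorem}
\begin{proof}
Suppose that $\partial F\ne\emptyset$. Write $F=E\cup F'$ as in the proof of Lemma \ref{handles}, starting with a collar $E$. We will keep $F'$ full. Choose $*\in E\cap F'$.

If $E$ is not full, let $\eta$ be $m$ modulo $m(H_1(E))$. Apply Lemma \ref{nerve} to $X=\cC(F')$ and $Z=\cB(F',\{*\},\eta)$. This time two systems are compatible if they are disjoint and their union is harmless. Then $Z_\sigma=\cB(F'\setminus\sigma,\{*\},\eta)$ and $X_z=\cC(F'\setminus z)$. The hypotheses hold by Lemma \ref{harmless} and by induction. So $\cC(F')$ reduces to the complexes $\cC(F'\setminus a)$, and adding a band along $a$ to $E$ enlarges $m(H_1(E))$. After at most four steps $E$ is full.

Six further reductions with $Z=\cTH(F',\{*\})$ add six handles to $E$. Now $E$ contains a nonseparating curve with class in $\cS$. Since $F'$ is full, the star of this curve in $\cC(F)$ contains $\cC(F')$.

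Finally let $F=N$. Choose a hyperbolic metric and a point $x$ on no closed geodesic. Geodesic representatives give a simplicial section of the forgetful map $\cC(N\setminus\{x\})\to\cC(N)$. So $\cC(N)$ is a retract of the complex of $N$ with a disc removed.
\end{proof}

\section{Vanishing of twisted homology}\label{s4}
Let $F$ be a compact connected surface with nonempty boundary or negative Euler characteristic. The pure braid group $P_s(F)$ is the fundamental group of the space of ordered configurations of $s$ points in the interior of $F$. This space is aspherical, and point pushing embeds $P_s(F)$ in the mapping class group of $F$ with $s$ marked points. An \emph{elementary braid} is a Dehn twist about the boundary of a disc containing exactly two of the points. By general position, elementary braids generate the kernel of the surjection $P_s(F)\to\pi_1(F)^s$.

\begin{lemma}\label{braid}
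Let $L$ be a $P_s(F)$-module. Then $H_q(P_s(F);L)=0$ for $q\le k$ in each of the following cases.
\begin{enumerate}
\item We have $s>2k$, the action factors through $\pi_1(F)^s$, and each factor contains an element $z$ such that $z-1$ is bijective on $L$.
\item The number $s$ is large, $2$ is invertible on $L$, and every elementary braid acts as $-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Replace $F$ by its interior. For a graph $\Theta$ with vertex set $J$, let $X_\Theta\subseteq F^J$ be defined by $x_a\ne x_b$ for all edges $ab$. Let $L$ be any $\pi_1(F)^J$-module. Call a factor \emph{active} if it contains an element $z$ with $z-1$ bijective on $L$. We show that if at least $s$ factors are active, then $H_q(X_\Theta;L)=0$ for $2q<s$. The complete graph gives the assertion.

If there are no edges, the homology vanishes even for $q<s$. Indeed, split off one active factor. By induction the homology of the remaining product vanishes below degree $s-1$. In degree $s-1$ it has no coinvariants, because $z-1$ acts bijectively on it.

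If $e$ is an edge, the complement of $X_\Theta$ in $X_{\Theta-e}$ is the closed submanifold $X_{\Theta/e}$ of codimension two. The Thom isomorphism gives an exact sequence
\[H_{q-1}(X_{\Theta/e};L')\to H_q(X_\Theta;L)\to H_q(X_{\Theta-e};L).\]
Here $L'$ is the restriction of $L$, twisted by the orientation character of the merged factor. It has at least $s-2$ active factors. Both outer groups vanish by induction on the number of edges.

(2) We use induction on $k$. By Lemma \ref{flow}, the complex of arcs joining distinct marked points is contractible. Apply (H2) to the action of $P_s(F)$ on it. The stabiliser of one arc has an infinite cyclic normal subgroup generated by an elementary braid. This subgroup has no homology with coefficients in $L$, so $E^1_{0,q}=0$ for all $q$.

Let $\sigma$ consist of at most $k+1$ arcs. Some piece $Q$ of $F\setminus\sigma$ contains $s'\ge(s-2k-2)/(k+2)$ marked points in its interior. The piece is $\pi_1$-injective in the complement of the other marked points. So $P_{s'}(Q)$ embeds in $P_s(F)$, by the Fadell--Neuwirth sequences. It is normalised by the elements of the stabiliser of $\sigma$ which preserve each piece, and hence is subnormal in that stabiliser. By induction and (H1), $E^1_{p,q}=0$ for $p\le k$ and $q\le k-1$. Thus all terms of total degree at most $k$ vanish.
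\end{proof}

\begin{lemma}\label{reduction}
Let $\cS$ be ample for $m$, let $G\le\M(N)$ preserve $\cS$ and $\ker m$, and let $K$ be a $G$-module. Suppose that $H_q(G_\sigma;K)=0$ for $q\le k$ and for all $\sigma\in\cC(N)$ with $s\le|\sigma|\le s+k$. If $g$ is sufficiently large in terms of $k$ and $s$, then $H_q(G;K)=0$ for $q\le k$.
\end{lemma}
\begin{proof}
We prove the same vanishing for all $\sigma$ with $|\sigma|<s$, by descending induction on $|\sigma|$. The link of $\sigma$ is $k$-acyclic by Theorem \ref{curves}. The stabilisers which occur in (H2) are groups $G_\tau$ with $|\sigma|<|\tau|\le s+k$, so the induction goes through. The case $\sigma=\emptyset$ is the assertion.
\end{proof}

\subsection{Pushing crosscaps.}
Let $\sigma$ be a system of $j<g-2$ disjoint one-sided curves. Collapsing them to points gives a closed surface $F$ with $j$ marked points. The blowup construction of \cite[Section 2.3]{Sz} identifies $\M(N)_\sigma$ with the group of mapping classes of $F$ fixing each marked point. By the Birman exact sequence, $\M(N)_\sigma$ has a normal subgroup $P_\sigma\cong P_j(F)$. For $\mu\in\sigma$, let $\pi_\mu\le P_\sigma$ be the subgroup which pushes only $\mu$.

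\begin{prop}\label{one}
Let $\cS$ be ample for $m$, with $w_1=1$ on $\cS$. Let $G\ge\I(N)$ preserve $\cS$ and $\ker m$, and let $K$ be a $G/\I(N)$-module. Suppose that for all $\sigma\in\cC(N)$ with $|\sigma|\le3k+1$ and all $\mu\in\sigma$, some element of $\pi_\mu$ has the following property: each of its $P_\sigma$-conjugates $z$ lies in $G$, and $z-1$ is bijective on $K$. If $g$ is large, then $H_q(G;K)=0$ for $q\le k$.
\end{prop}
\begin{proof}
Let $2k+1\le|\sigma|\le3k+1$, and put $L=\Ind_{G\cap P_\sigma}^{P_\sigma}K$. Elementary braids become twists about separating curves of $N$. They lie in $\I(N)$, so they act trivially on $L$. By the hypothesis, Lemma \ref{braid}(1) applies to $L$. Shapiro's lemma gives $H_q(G\cap P_\sigma;K)=0$ for $q\le k$. Now apply (H1) and Lemma \ref{reduction}.
\end{proof}

\begin{cor}\label{twist}
If $g$ is large, then $H_q(\T(N);\Q)\to H_q(\M(N);\Q)$ is an isomorphism for $q\le k$.
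\end{cor}
\begin{proof}
We must show that $G=\M(N)$ has no homology in these degrees with coefficients in the determinant character. Take $m=w_1$ and $\cS=w_1^{-1}(1)$. This set is ample by Lemma \ref{handle}. The complement of a harmless system is nonorientable. So $\pi_\mu$ contains a crosscap slide, which has determinant $-1$. Proposition \ref{one} applies.
\end{proof}

\subsection{Pushing one side of a two-sided curve.}
Crosscap slides act trivially modulo $2$, so to study $O_g$ we need a second construction. For $x\in H_1(N;\Z_2)$ with $x\cdot x=0$, and $c\in\lr{x,w}^\perp$, define isometries
\[t_x(y)=y+(y\cdot x)x,\qquad E(c,x)(y)=y+(y\cdot c)x+(y\cdot x)c.\]
A direct computation gives
\begin{equation}\label{eichler}
E(c,x)E(c',x)=E(c+c',x)\,t_x^{\,c\cdot c'},\qquad E(x,x)=1.
\end{equation}
Hence $t_x$ and the $E(c,x)$ generate an elementary abelian $2$-group $U_x\le O_g$.

\begin{prop}\label{two}
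Let $x\cdot x=0$ and $x\ne0,w$, and let $\chi\colon U_x\to\{\pm1\}$ be a nontrivial character. Suppose that either
\begin{enumerate}
\item $G$ is the preimage of $U_x$ in $\M(N)$ and $K=\Zh\otimes\chi$, or
\item $G$ is the preimage of $U_x$ in $\T(N)$ and $K=W\otimes\chi$, where $W$ is an algebraic representation of $\SL(V)$.
\end{enumerate}
If $g$ is large, then $H_q(G;K)=0$ for $q\le k$.
\end{prop}
\begin{proof}
\emph{The complex.} Define $\kappa\colon\lr{x,w}^\perp\to\Z_2$ by $\chi(E(c,x))=(-1)^{\kappa(c)}$. Let $\cS$ consist of the classes whose reduction $c$ lies in $\lr{x,w}^\perp$ and has $\kappa(c)=1$.

If $\chi(t_x)=1$, then $\kappa$ is linear and nonzero by \eqref{eichler}. Choose $y$ with $\kappa(c)=y\cdot c$, and note that $y\cdot x=0$. If $\chi(t_x)=-1$, put $y=0$. In both cases let $m(c)=(x\cdot c,\,w\cdot c,\,y\cdot c)$.

In the first case $\cS=m^{-1}(0,0,1)$ is ample by Lemma \ref{handle}. In the second, $\kappa(a+b)=\kappa(a)+\kappa(b)+1$ for a basis $a,b$ of a null handle. So every null handle contains a nonseparating curve with class in $\cS$, and $\cS$ is again ample. The group $U_x$ fixes $x$ and $w$, and changes $y$ and each $c\in\lr{x,w}^\perp$ only by multiples of $x$. Thus $G$ preserves $\cS$ and $\ker m$.

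By Lemma \ref{reduction} it suffices to prove the vanishing for $G_\sigma$, where $\sigma=\{c_1,\dots,c_j\}\in\cC(N)$ and $j$ is large.

\emph{The pushing subgroup.} The curves $c_i$ are two-sided. Let $c_i^\pm$ be the boundary circles of $N\setminus\sigma$. Cap each $c_i^+$ by a disc with marked centre, to obtain a surface $F$. Let $P$ be the kernel of $\M(N\setminus\sigma)\to\M(F)$, and let $\pi_i\triangleleft P$ be the kernel of capping $c_i^+$ alone. The group $P$ is a central extension of $P_j^+(F)$ by the twists $T_{c_i^+}$. Here $P_j^+(F)$ consists of the pure braids all of whose strands preserve orientation.

The kernel of $\M(N\setminus\sigma)\to\M(N)$ is generated by the elements $T_{c_i^+}T_{c_i^-}^{-1}$ \cite[Theorem 3.6]{St}, so it meets $P$ trivially. Thus $P$ is a subnormal subgroup of $\M(N)_\sigma$. By (H1) it suffices to treat $G\cap P$.

The group $P$ acts trivially on the successive quotients of the filtration of $V$ given by the span of the $c_i$ and the image of $H_1(N\setminus\sigma;\Q)$. Hence $P\le\T(N)$, and $W$ has a finite filtration with trivial $P$-modules as quotients. We may therefore assume that $K=R\otimes\chi$, where $R$ is $\Zh$ or $\Q$. Put $L=\Ind_{G\cap P}^PK$. We must show that $H_q(P;L)=0$ for $q\le k$. The action on $L$ factors through the image of $P$ in $O_g$.

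Consider a push of $c_i^+$ along a loop with class $u$ modulo $2$. It acts trivially on $c_i^\perp/\lr{c_i}$, and it adds $u$, modulo $c_i$, to a class meeting $c_i$ once. So it acts as $E(u,c_i)$ up to a power of $t_{c_i}$. In particular $\pi_i$ acts through an elementary abelian $2$-group. As $x$ is orthogonal to $w$ and to $\sigma$, we can take $u=x$. Hence some element of $G\cap\pi_i$ acts as $E(c_i,x)$, on which $\chi=-1$. Since $\pi_i$ is normal in $P$, this gives
\begin{equation}\label{coinv}
H_0(\pi_i;L)=0.
\end{equation}

\emph{Decomposition of $L$.} The involutions $t_{c_i}$ and $t_{c_i+c_l}$ lie in the centre of the image of $P$. We may replace $L$ by one of their common eigenspaces. If some $t_{c_i}$ acts as $-1$, all homology vanishes, because $T_{c_i}$ is central in $P$. Otherwise $L$ is a $P_j^+(F)$-module, and it suffices to prove the vanishing for this quotient of $P$.

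An elementary braid on the points $i,l$ now acts by the sign $t_{c_i+c_l}$. By Ramsey's theorem, there is a set of $s$ points, with $s$ large, on which these signs are all equal. Moving only these points gives a normal subgroup $P_s^+(F')$, where $F'$ is $F$ with the other discs removed. By (H1) it suffices to treat this subgroup.

If the common sign is $-1$, apply Lemma \ref{braid}(2) to the module induced to $P_s(F')$.

If it is $+1$, the action factors through $(\pi^+)^s$, where $\pi^+\le\pi_1(F')$ is the orientation preserving subgroup. Then $L$ splits into eigenspaces. On each of them the $i$-th factor acts by a character $\chi_i\colon\pi^+\to\{\pm1\}$, which is nontrivial by \eqref{coinv}. On the module induced from this eigenspace to $P_s(F')$, the same factor acts through $\chi_i$ and at most one other conjugate of $\chi_i$. A group is not a union of two proper subgroups, so some element of this factor acts as $-1$. Lemma \ref{braid}(1) completes the proof.
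\end{proof}

\section{The level 2 mapping class group}\label{s5}
The action on $w^\perp$ identifies $O_{2r+1}$ with $\Sp(2r,\Z_2)$. The action on $w^\perp/\lr{w}$ gives a retraction $O_{2r+2}\to O_{2r+1}$ whose kernel is a $2$-group. Hence $O_\infty=\bigcup O_g$ is the perfect group $\Sp(\infty,\Z_2)$. By homological stability for symplectic groups \cite{Ch2}, the inclusion $O_g\to O_\infty$ induces isomorphisms on $H_q(-;\Zh)$ for $q\le k$ when $g$ is large.

Let $\cF$ be the homotopy fibre of the map of plus constructions
\[\Omega_0^\infty MTO(2)\simeq B\M_\infty^+\longrightarrow B\Sp(\infty,\Z_2)^+\]
induced by the action on homology modulo $2$.

\begin{theorem}\label{level}
For every $k$ and all sufficiently large $g$, the group $\M(N_g)$ acts trivially on $H_k(\Y(N_g);\Zh)$, and
\[H_k(\Y(N_g);\Zh)\cong H_k(\cF;\Zh).\]
\end{theorem}
\begin{proof}
Let $x$, $\chi$ and $G$ be as in Proposition \ref{two}(1). By Theorem \ref{seq}, $G/\Y(N)=U_x$. So $H_k(G;\Zh\otimes\chi)$ is the $\chi$-eigenspace of $H_k(\Y(N);\Zh)$. All the nontrivial eigenspaces vanish, and hence $t_x$ acts trivially.

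These $t_x$ generate $O_g$. Indeed, $O_g$ is the image of $\T(N)$, so it is generated by transvections. If $w\cdot w=0$, then $w$ lies in a three-dimensional totally isotropic subspace. The product of the transvections in the seven nonzero vectors of this subspace is the identity, so $t_w$ is not needed. This proves the first assertion.

Let $\cF_g$ and $\cF_{g,1}$ be the homotopy fibres of the maps from $B\M(N_g)$ and $B\M(N_{g,1})$ to the simply connected space $BO_\infty^+$. Compare the fibration $B\Y(N)\to B\M(N)\to BO_g$ with $\cF_g\to B\M(N)\to BO_\infty^+$. By the first assertion, applied in a larger range of degrees, (H3) is available with coefficients in $\Zh$. It gives $H_k(\Y(N);\Zh)\cong H_k(\cF_g;\Zh)$. By Theorem \ref{wahl} and (H3), the maps $\cF_g\leftarrow\cF_{g,1}\to\cF$ also induce isomorphisms on $H_k$.
\end{proof}

\section{The Torelli group}\label{s6}
By Theorem \ref{seq}, the group $Q=\GL(n,\Z)[2]$ acts on $H_k(\I(N))$. An automorphism $t$ of an abelian group is \emph{locally unipotent} if every element is killed by a power of $t-1$.

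\begin{prop}\label{unip}
If $g$ is large, then every even transvection is locally unipotent on $H_k(\I(N))$.
\end{prop}
\begin{proof}
Let $\xi\colon H_1(N)\to\Z$ be onto, and suppose first that $\xi\not\equiv w_1$ modulo $2$. For $v\in\ker\xi$ put
\[u_v(y)=y+2\xi(y)v.\]
These maps form a free abelian group $U\le Q$. Let $G$ be its preimage in $\Y(N)$, let $R=\Z[U]$, and let $J\subset R$ be the augmentation ideal. Let $\mathfrak p$ be a prime ideal of $R$ not containing $J$. By Shapiro's lemma and exactness of localisation,
\[H_k(\I(N))_{\mathfrak p}=H_k(G;R_{\mathfrak p}).\]
We show that this group vanishes, by checking the hypotheses of Proposition \ref{one}.

\emph{The marking.} The classes $v$ with $u_v-1\in\mathfrak p$ form a proper subgroup of $\ker\xi$. Choose a prime $p$ and an epimorphism $\eta\colon\ker\xi\to\Z_p$ killing this subgroup, and extend $\eta$ to $H_1(N)$. Put
\begin{gather*}
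m=(\xi\bmod 2p,\ \eta,\ w_1),\\
\cS=\{v:\ \xi(v)=0,\ \eta(v)\ne0,\ w_1(v)=1\}.
\end{gather*}
The group $G$ fixes $\ker\xi$ pointwise, fixes $\xi$ and $w_1$, and changes $\eta$ by multiples of $\xi$. So it preserves $\cS$ and $\ker m$.

\emph{Ampleness.} Both $\eta$ and $w_1$ are nonzero on $\ker\xi$, so $\cS$ has an element $v$. Let $E$ be full with $h(E)\ge12$. Choose $v_0,v_1\in H_1(E)$ with $m(v_0)=m(v)$ and $\xi(v_1)\equiv1$ modulo $2p$. The class $\xi(v_1)v_0-\xi(v_0)v_1$ is killed by $\xi$ and has marking $m(v)$, so it lies in $\cS$. Lemma \ref{handle}, with $f=(\xi,\eta,w_1)$, gives a nonseparating curve in $E$ with class in $\cS$.

\emph{The pushes.} Let $\mu\in\sigma\in\cC(N)$, and let $F$ be obtained by collapsing $\sigma$. Since $\xi$ vanishes on $\sigma$, it is pulled back from $F$. There it is a sum of classes $\xi_\gamma$ dual to cooriented simple closed curves $\gamma$. We may move each $\gamma$ so that it passes through the marked point of $\mu$ and no other.

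By \cite[Lemma 2.1]{Sz}, pushing $\mu$ along $\gamma$ gives $T_\beta T_\delta^{-1}$, where $\beta$ and $\delta$ run parallel to $\gamma$ on the two sides of $\mu$. Since $[\beta]-[\delta]=\pm2[\mu]$, this map acts by $y\mapsto y\pm2\xi_\gamma(y)[\mu]$. A product of such pushes and their inverses is an element of $\pi_\mu$ acting as $u_{[\mu]}$. The group $P_\sigma$ fixes $\xi$ and sends $[\mu]$ to $\pm[\mu]$, so the conjugates of this element act as $u_{[\mu]}^{\pm1}$. Finally $u_{[\mu]}^{\pm1}-1$ is invertible in $R_{\mathfrak p}$, because $\eta(\mu)\ne0$.

Thus $H_k(\I(N))_{\mathfrak p}=0$. For any $a\in H_k(\I(N))$, every prime containing the annihilator of $a$ therefore contains $J$. Hence a power of $J$ kills $a$, and all elements of $U$ are locally unipotent.

An even transvection has the form $y\mapsto y+2\xi(y)v$, with $\xi$ onto and $\xi(v)=0$. It remains to consider $\xi\equiv w_1$ modulo $2$. Choose $\xi'$ so that $\xi,\xi'$ are part of a basis of the annihilator of $v$. The case already proved applies to $\xi'$ and to $\xi-\xi'$. Our transvection is then a product of two commuting locally unipotent maps, so it is locally unipotent.
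\end{proof}

\begin{theorem}\label{fg}
For every $k$ and all sufficiently large $g$, the abelian group $H_k(\I(N_g);\Z)$ is finitely generated.
\end{theorem}
\begin{proof}
We use induction on $k$. Since $\Y(N)$ is of type $FP_\infty$, the groups $H_q=H_q(\I(N))$ are the homology of a complex $C_*$ of finitely generated free $\Z[Q]$-modules. Let $Z_q$ and $B_q$ be its cycles and boundaries. The group $Q$ is of type $FP_\infty$, and hence so is every $\Z[Q]$-module which is finitely generated over $\Z$. This applies to $H_q$ for $q<k$. Starting from $Z_0=C_0$, the sequences
\[0\to B_q\to Z_q\to H_q\to0,\qquad 0\to Z_{q+1}\to C_{q+1}\to B_q\to0\]
show that $Z_k$ is of type $FP_\infty$. So $H_k$ is finitely generated over $\Z[Q]$.

There are even transvections $t_1,\dots,t_l$ and a finite set $\Phi\subset Q$ such that
\[Q=\lr{t_1}\cdots\lr{t_l}\Phi.\]
To see this, use Theorem \ref{arith}(2) to write an element of $Q$, up to a fixed diagonal matrix, as $e_1^{a_1}\cdots e_r^{a_r}$ for a fixed sequence of elementary matrices. Write $a_i=2b_i+\epsilon_i$ with $\epsilon_i\in\{0,1\}$, and move the factors $e_i^{\epsilon_i}$ to the right. This gives a product of the required form for each of the finitely many parity patterns, and we concatenate these products.

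By Proposition \ref{unip}, the $\lr{t_i}$-translates of a finitely generated subgroup of $H_k$ span a finitely generated subgroup. Start with the subgroup spanned by the $\Phi$-translates of finitely many $\Z[Q]$-generators, and apply this for $i=l,\dots,1$. The result is all of $H_k$.
\end{proof}

\begin{theorem}\label{alg}
For every $k$ and all sufficiently large $g$, the action of $\T(N_g)$ on $H_k(\I(N_g);\Q)$ is pulled back from an algebraic representation of $\SL(V)$.
\end{theorem}
\begin{proof}
We use induction on $k$. Put $\Gamma=\T(N)/\I(N)$. This group maps with finite kernel onto a finite index subgroup of $\SL(n,\Z)$. So Theorem \ref{arith}(4) holds for its finite index subgroups. Let $\rho$ be the representation of $\Gamma$ on $M=H_k(\I(N);\Q)$, which is finite dimensional by Theorem \ref{fg}.

By Theorem \ref{arith}(3), $\rho$ agrees with an algebraic representation $\rho_0$ on a normal subgroup $\Lambda$ of finite index. For $\gamma\in\Gamma$, the map $\rho_1(\gamma)=\rho_0(\gamma)^{-1}\rho(\gamma)$ commutes with $\rho_0(\Lambda)$. By Zariski density it commutes with the whole image of $\rho_0$. Hence $\rho_1$ is a representation with finite image.

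If $t$ is an even transvection, then $\rho(t)$ and $\rho_0(t)$ are commuting unipotent maps. So $\rho_1(t)$ is unipotent of finite order, and therefore trivial. By Theorems \ref{arith}(3) and \ref{seq}, $\rho_1$ factors through $O_g$.

Suppose that $\rho_1$ is nontrivial. As in the proof of Theorem \ref{level}, it is nontrivial on some $U_x$ with $x\neq 0,w$. Let $W\subseteq M$ be a nonzero eigenspace for a nontrivial character $\chi$ of $U_x$, regarded as an algebraic representation through $\rho_0$. Let $G$ be the preimage of $U_x$ in $\T(N)$, and put $\overline G=G/\I(N)$. Consider the spectral sequence
\[E^2_{p,q}=H_p\bigl(\overline G;H_q(\I(N);\Q)\otimes W^*\otimes\chi\bigr)\Longrightarrow H_{p+q}(G;W^*\otimes\chi).\]
The $\overline G$-module $W\otimes\chi$ is a summand of $M$, so $E^2_{0,k}\ne0$.

For $q<k$, the module $W'=H_q(\I(N);\Q)\otimes W^*$ is algebraic by induction. For the index two subgroup $\ker\chi\le\overline G$ we have
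\[H_p(\ker\chi;W')=H_p(\overline G;W')\oplus H_p(\overline G;W'\otimes\chi).\]
By Theorem \ref{arith}(4), the last summand vanishes for $p\le k+1$. Thus $E^2_{0,k}$ survives, contradicting Proposition \ref{two}(2).
\end{proof}

\begin{theorem}\label{rational}
For every $k$ and all sufficiently large $g$ the following holds. If $G$ is a finite index subgroup of $\M(N_g)$ containing $\I(N_g)$, then restriction gives an isomorphism
\[\Q[\zeta_1,\zeta_2,\dots]\longrightarrow H^*(G;\Q)\]
in degrees at most $k$.
\end{theorem}
\begin{proof}
Restriction to a finite index subgroup is injective on rational cohomology. So we may replace $G$ by $G\cap\T(N)$. Compare the Hochschild--Serre spectral sequences of $G$ and of $\T(N)$ with respect to $\I(N)$. By Theorems \ref{alg} and \ref{arith}(4), their second pages agree in any given range of degrees once $g$ is large enough, independently of $G$. Hence $H^q(\T(N);\Q)\cong H^q(G;\Q)$ for $q\le k$. Corollary \ref{twist} and Theorem \ref{wahl} finish the proof.
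\end{proof}

\begin{cor}
If $g$ is large, then $H_k(\Y(N_g);\Z)$ is finite unless $4$ divides $k$. If $k=4j$, its rank is the number of partitions of $j$.
\end{cor}

For the Torelli group itself there are more invariant classes. They come from the Borel classes, as in the work of Habiro and Katada \cite{HaKa} on automorphisms of free groups.

\begin{cor}\label{invariants}
If $g$ is large, then in degrees at most $k$
\[H^*(\I(N_g);\Q)^{\T(N_g)}\cong\Q[\zeta_1,\zeta_2,\dots]\otimes\Q[\tau_1,\tau_2,\dots],\qquad\deg\tau_i=4i.\]
\end{cor}
\begin{proof}
Put $\Gamma=\T(N)/\I(N)$. Let $\mathbf K$ be the product of the spaces $K(\Q,4i+1)$ for $1\le i\le r$, where $r$ is large. Take $g$ large compared with $r$. The Borel classes define a map $B\Gamma\to\mathbf K$, which is an isomorphism on rational cohomology in degrees at most $4r$.

The composition $B\T(N)\to\mathbf K$ is null-homotopic, since $\T(N)$ has no rational cohomology in the relevant odd degrees. Its homotopy fibre is therefore $B\T(N)\times\Omega\mathbf K$, whose cohomology is the stated algebra in degrees at most $k$. Compare this fibration with $B\I(N)\to B\T(N)\to B\Gamma$. By Theorems \ref{alg} and \ref{arith}(4), the second page for the latter is
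\[H^*(\Gamma;\Q)\otimes H^*(\I(N);\Q)^{\T(N)}\]
in the relevant range. The result follows from (H3).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BMS} H. Bass, J. Milnor, J.-P. Serre, Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\Sp_{2n}$ $(n\ge2)$, Publ. Math. IH\'ES 33 (1967).
\bibitem{Bo} A. Borel, Stable real cohomology of arithmetic groups, Ann. Sci. \'Ecole Norm. Sup. 7 (1974); Part II in: Manifolds and Lie groups, Birkh\"auser, 1981.
\bibitem{BS} A. Borel, J.-P. Serre, Corners and arithmetic groups, Comment. Math. Helv. 48 (1973).
\bibitem{Br} K. S. Brown, Cohomology of groups, Springer, 1982.
\bibitem{CK} D. Carter, G. Keller, Bounded elementary generation of $\SL_n(\mathcal O)$, Amer. J. Math. 105 (1983).
\bibitem{Ch1} R. Charney, On the problem of homology stability for congruence subgroups, Comm. Algebra 12 (1984).
\bibitem{Ch2} R. Charney, A generalization of a theorem of Vogtmann, J. Pure Appl. Algebra 44 (1987).
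\bibitem{Gai} A. A. Gaifullin, Finite generation, algebraicity, and representation stability for homology of Torelli groups, arXiv:2606.13517.
\bibitem{GMTW} S. Galatius, I. Madsen, U. Tillmann, M. Weiss, The homotopy type of the cobordism category, Acta Math. 202 (2009).
\bibitem{HaKa} K. Habiro, M. Katada, On the stable cohomology of the IA-automorphism groups of free groups, preprint, 2022.
\bibitem{Ha} A. Hatcher, On triangulations of surfaces, Topology Appl. 40 (1991).
\bibitem{HK} S. Hirose, R. Kobayashi, A normal generating set for the Torelli group of a non-orientable closed surface, arXiv:1412.2222.
\bibitem{HS} S. Hirose, M. Sato, A minimal generating set of the level 2 mapping class group of a non-orientable surface, Math. Proc. Cambridge Philos. Soc. 157 (2014).
\bibitem{Iv} N. V. Ivanov, Complexes of curves and the Teichm\"uller modular group, Russian Math. Surveys 42 (1987).
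\bibitem{LS} J.-S. Li, B. Sun, Low degree cohomologies of congruence groups, Sci. China Math. 62 (2019).
\bibitem{MP} J. D. McCarthy, U. Pinkall, Representing homology automorphisms of nonorientable surfaces, Max Planck Institute preprint, 1985.
\bibitem{MvdK} B. Mirzaii, W. van der Kallen, Homology stability for unitary groups, Doc. Math. 7 (2002).
\bibitem{Put1} A. Putman, Partial Torelli groups and homological stability, Algebr. Geom. Topol. 23 (2023).
\bibitem{Put2} A. Putman, The stable cohomology of the moduli space of curves with level structures, preprint, 2022.
\bibitem{St} M. Stukow, Commensurability of geometric subgroups of mapping class groups, Geom. Dedicata 143 (2009).
\bibitem{Sz} B. Szepietowski, Crosscap slides and the level 2 mapping class group of a nonorientable surface, Geom. Dedicata 160 (2012).
\bibitem{Sz2} B. Szepietowski, A finite generating set for the level 2 mapping class group of a nonorientable surface, Kodai Math. J. 36 (2013).
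\bibitem{Wahl} N. Wahl, Homological stability for the mapping class groups of non-orientable surfaces, Invent. Math. 171 (2008).
\bibitem{Ze} E. C. Zeeman, A proof of the comparison theorem for spectral sequences, Proc. Cambridge Philos. Soc. 53 (1957).
\end{thebibliography}

\end{document}
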